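\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
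\newcommand{\bM}{\mathbf{M}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Quantization of Exact Algebraic Lagrangians with Arbitrary First Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L\subset T^*X$ be a smooth exact algebraic Lagrangian. Dodd conjectured a criterion for $L$ to be the constant arithmetic support of a holonomic $\cD_X$-module of multiplicity one, as well as a classification of such modules. He treated the case $H^1_{dR}(L)=0$; examples of Kanel-Belov and Fedorov show that a further hypothesis is needed even there. We prove that Dodd's criterion is always necessary. Under explicit conditions at infinity, and with no condition on the cohomology of $L$, we prove both conjectures and extend them to all multiplicities: the modules with constant arithmetic support $L$ form a category equivalent to that of $\omega_{L/X}^{1/2}$-twisted flat connections on $L$ with vanishing $p$-curvature. The main step shows, by a Borel--Dwork argument, that the deformation of these objects in the Planck parameter is given by rational functions.
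\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The principle of quantization predicts that a Lagrangian $L\subset T^*X$, together with a flat bundle on $L$ twisted by half-forms, determines a system of linear differential equations on $X$. When the Planck parameter $\lambda$ is a formal variable this is a theorem; see \cite{DS}, \cite{BGKP}, and, in positive characteristic, \cite{Mu}. However, the formal solution may diverge, and so it need not give a $\cD_X$-module at $\lambda=1$.

Kontsevich \cite{Ko} proposed to recover the Lagrangian of an actual holonomic $\cD_X$-module $M$ by reduction modulo $p$. Let $X$ be a smooth connected quasi-projective complex variety of dimension $n$. Choose models over a finitely generated ring $R\subset\CC$, and a map $R\to k$ to a perfect field of characteristic $p$. The center of $\cD_{X_k}$ is the ring of functions on $T^*X_k^{(1)}$. The support of $M_k$ there is called the $p$-support, and it is Lagrangian for $p\gg0$ by a theorem of Bitoun \cite{Bi}. Following \cite[Definition 1.1]{Do}, we make the

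\begin{defn}
Let $L\subset T^*X$ be an irreducible closed Lagrangian subvariety. We write $\cC(L)$ for the category of holonomic modules $M$ such that, for $p\gg0$, the sheaf $M_k$ is supported on $L_k^{(1)}$ and is generically a vector bundle on it. If this bundle has rank $mp^n>0$, then $M$ has \emph{constant arithmetic support $L$, with multiplicity $m$}.
\end{defn}

From now on $L$ is smooth, and $\pi:L\to X$ is the projection.

\begin{defn}
A \emph{twisted connection} on $L$ is a vector bundle $\cV$ with a flat connection on $\cV\otimes\omega_{L/X}^{-1/2}$. (The square root exists \'etale locally and is ambiguous only by a sign, so this makes sense.) We write $\cT(L)$ for the category of twisted connections whose $p$-curvature vanishes for $p\gg0$. We call $L$ \emph{unobstructed} if $c_1(\omega_{L/X})$ takes even values on $H_2(L,\ZZ)$.
\end{defn}

This condition agrees with the one which Dodd formulates through his monodromy divisor, and with the one suggested to him by Kontsevich (Lemma \ref{lem:obstruction} and Remark \ref{rem:monodromy}). Conjectures 1.6 and 1.4 of \cite{Do} therefore read as follows.

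\begin{conjecture}[Dodd]\label{conj}
1) If $L$ is exact, then $\cC(L)$ contains a module of multiplicity one iff $L$ is unobstructed.

2) Such modules, if they exist, form a torsor over the group $\pi^*$ of finite order characters of $\pi_1(L)$.
\end{conjecture}

The main theorem of \cite{Do} (Theorem 1.7) asserts existence, the torsor property, and $\Ext^1(M,M)=0$, for unobstructed $L$ with $H^1_{dR}(L)=0$. This hypothesis makes all the deformations in the proof unique. Kanel-Belov and Fedorov \cite{KF} have since found Lagrangians $\Aff^n\subset T^*\Aff^n$, $n\geq2$, which carry no module of multiplicity one. So Dodd's statement requires a condition on the embedding, and they ask which conditions suffice. They also settle the case where $X$ is an affine curve and $H_1(L,\ZZ)=0$, and they quantize some explicit curves with $H^1\neq0$.

Our conditions concern the behavior of $L$ at infinity. To state them, suppose that $\pi$ is finite. For affine $X$ this can always be arranged without changing $\cC(L)$ (Lemma \ref{lem:finite}). Suppose also that $L$ is exact, so that the canonical one-form satisfies $\theta|_L=df$. Fix a normal projective compactification $\bar X$ of $X$. Along a prime divisor in $\bar X\setminus X$, the function $f$ has $r=\deg\pi$ branches $f_1,\dots,f_r$, which are Puiseux series.

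\begin{defn}
$L$ is \emph{separated} if, along every such divisor, each difference $f_i-f_j$ with $i\neq j$ has a pole. It is \emph{weakly separated} if each such difference has a pole or a zero.
\end{defn}

The second condition lives in codimension two. It asks that $L$ extend smoothly there, after splitting, shifting and rescaling.

\begin{defn}\label{def:tame}
Let $\tilde X$ be a normal projective compactification of $X$ dominating $\bar X$. A point of $\tilde X$ is \emph{tame} if it has an analytic neighborhood $\Delta/G$, with $G$ finite and $\Delta$ a neighborhood of $0$ in $\CC^n$, such that the following hold outside a subset of codimension two.

a) The preimage of $X$ is $\Delta^*=\{w_1\cdots w_l\neq0\}$, with $l\geq0$, and $\Delta^*\to X$ is \'etale.

b) The pullback of the cover $L\to X$ is a disjoint union of covers $L_a|_{\Delta^*}$. Here $L_a\subset T^*\Delta$ is a smooth Lagrangian germ, finite over $\Delta$, on which $w_1,\dots,w_l$ are part of a coordinate system.

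c) On $L_a$ we have $f=q_a+\phi_a/\varrho_a$, where $d\phi_a=\theta|_{L_a}$, $q_a\in\cO_\Delta[1/w_1\cdots w_l]$, and $\varrho_a\in\cO_\Delta$ is invertible on $\Delta^*$.

We call $L$ \emph{tame} if, for some $\tilde X$, every point outside a closed algebraic subset of codimension three is tame.
\end{defn}

Every point of $X$ is tame, and so is a general point of each boundary divisor. In particular $L$ is always tame when $X$ is a curve. Here is the main theorem.

\begin{thm}\label{thm:main}
Let $L\subset T^*X$ be a smooth connected Lagrangian.

1) Suppose that $X$ is affine or that $\pi$ is finite. If $\cC(L)$ contains a module of odd multiplicity, then $L$ is unobstructed.

Suppose now that $L$ is exact and that $\pi$ is finite.

2) If $L$ is weakly separated and tame, there is a faithful functor $\mathsf Q:\cT(L)\to\cC(L)$ which takes rank to multiplicity. In particular, $L$ is a constant arithmetic support of multiplicity one iff it is unobstructed.

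3) If $L$ is separated, there is a fully faithful functor $\mu:\cC(L)\to\cT(L)$ which takes multiplicity to rank, and there are injections
\[
\Ext^1_{\cD_X}(M,M')\to H^1_{dR}\bigl(L,\sHom(\mu M,\mu M')\bigr).
\]

4) If $L$ is separated and tame, then $\mathsf Q$ and $\mu$ are inverse equivalences, and these injections are isomorphisms. In particular, for unobstructed $L$, the modules $M$ of multiplicity one are irreducible, form a torsor over $\pi^*$, and satisfy $\Ext^1(M,M)\cong H^1_{dR}(L)$.
\end{thm}

\begin{rem}
One would like to have 2)--4) with no condition at infinity, but that is false. Example \ref{ex:umbrella} gives a separated, unobstructed $L$ with $\cC(L)=0$. On an affine curve, the formula for $\Ext^1(M,M)$ holds \emph{if and only if} $L$ is separated (Proposition \ref{prop:curves}). For separated $L$ which are not tame, Theorem \ref{thm:equivalence} identifies the image of $\mu$. We do not classify $\cC(L)$ for non-separated $L$, and for non-exact $L$ we prove only 1).
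\end{rem}

Since nothing is required in codimension three, the theorem also covers some singular Lagrangians. For example, we shall deduce the

\begin{cor}\label{cor:legendrian}
Let $L\subset T^*\Aff^n$, $n\geq3$, be the cone over a smooth connected Legendrian subvariety of $\PP^{2n-1}$. Then $\cC(L)$ is equivalent to $\cT(L\setminus\{0\})$.
\end{cor}

\subsection{Key ideas of the paper}

We join an object $V$ of $\cT(L)$, placed at $\lambda=0$, to an object $M$ of $\cC(L)$, placed at $\lambda=1$. Each of them has a canonical formal deformation in $\lambda$. After restriction to a generic curve, we record this deformation as a moving subspace of a fixed space of Laurent series. This is the description of quantum curves by the Sato Grassmannian (see \cite{LS}), and the problem becomes to prove that the coordinates of the subspace are rational in $\lambda$.

Over the $p$-adic numbers, the whole dependence on $\lambda$ comes from a stationary phase operator at the branch points. The coefficient of $\lambda^k$ in this operator contains the factor $(2k-1)!!$. When the $p$-curvature vanishes, enough of this factor survives to give convergence for $|\lambda|\leq p^{1/(3p)}$. Such divisibility is familiar from Andr\'e's arithmetic Gevrey series \cite{An}. Since $\prod_p p^{1/(3p)}=\infty$, the Borel--Dwork argument \cite{Dw} gives rationality as soon as the coordinates have at most exponential size. We bound their size by showing that they solve a differential equation with regular linearization. The first cohomology of $L$ contributes only a trivial differential module to this linearization, which is why it need not vanish.

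\subsection{Notations and conventions}

A \emph{connection} is a vector bundle with a flat algebraic connection. In characteristic $p$, $\cD$ denotes crystalline differential operators. The phrase ``for $p\gg0$'' allows us to enlarge $R$, which we take to be smooth over $\ZZ$. We write $e^f$ for $(\cO,d+df)$. On a module of the form $V[[\lambda]]e^{f/\lambda}$ the relevant operators are $\lambda\nabla+df$ and $\Theta=\lambda^2\partial_\lambda-f$.

For finite $\pi$, we let $U\subset X$ be the complement of the branch divisor. The Jacobian trivializes $\omega_{L/X}$ on $L_U$. A twisted connection $\cV$ is then the same thing as a connection $V$ on $L_U$ which, along each component of $L\setminus L_U$ of ramification index $e$, is regular with scalar monodromy $(-1)^{e-1}$. The bundle $\cV$ is the extension of $V$ with residue $-(e-1)/2$.

We use two arithmetic theorems. A connection whose $p$-curvature is nilpotent for $p\gg0$ is regular; if the $p$-curvature vanishes, its local monodromies have finite order \cite[Theorem 13.0]{Ka}. A connection of rank one has vanishing $p$-curvature for $p\gg0$ iff it has finite order (Chudnovsky, Andr\'e, Bost; see \cite[Theorem 1.3]{Do}).

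We also use the classical $\lambda$-adic splitting lemma: a $\lambda$-adically complete module, with commuting operators such as $\lambda\nabla$ or $\Theta$, splits uniquely along any decomposition of their joint spectrum modulo $\lambda$ into disjoint closed pieces. A differential module over a field of Laurent series is \emph{quasi-unipotent} if it is finite dimensional and regular, with rational exponents. This class is closed under subquotients and extensions.

\section{The Obstruction to Quantization}

In this chapter we reduce to the case of a finite projection, and we prove part 1) of Theorem \ref{thm:main}. Exactness plays no role, and a single large prime will be enough.

\subsection{Finite projections}

\begin{lem}\label{lem:finite}
1) If $X$ is affine, there is a Lagrangian $L'\subset T^*\Aff^N$, finite over $\Aff^N$, which is an affine space bundle over $L$. It is exact iff $L$ is, and $\omega_{L'}$ is the pullback of $\omega_{L/X}\otimes\omega_X^2$. There is an equivalence $\cC(L)\cong\cC(L')$ preserving multiplicities and $\Ext$ groups.

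2) If $\pi$ is finite, an object of $\cC(L)$ of multiplicity $m$ is a connection of rank $mr$, and its reductions are killed by the ideal of $L_k^{(1)}$.
\end{lem}

\begin{proof}
1) Embed $X$ in $\Aff^N$, take the preimage of $L$ in $T^*\Aff^N|_X$, and apply a general $\sigma\in\mathrm{Sp}_{2N}$. The preimage meets the hyperplane at infinity $\PP^{2N-1}$ in dimension $N-1$. By Kleiman's transversality theorem, its translate misses the $\PP^{N-1}$ of fibre directions, so the projection is finite. The equivalence is Kashiwara's, followed by $\sigma$. Both steps transform $p$-supports in the evident way; see \cite[Lemma 2.2 and \S1.2]{Do}.

2) The reductions $M_k$ are $\cO$-coherent. Choose a good filtration whose graded pieces are locally free over $R$. Then only finitely many of these pieces are nonzero, so $M$ is a connection. Its reductions are torsion free, and the last assertion can be checked generically.
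\end{proof}

\begin{lem}\label{lem:obstruction}
The following are equivalent: (i) $L$ is unobstructed; (ii) $\cT(L)$ has an object of rank one; (iii) some line bundle has Chern class $\frac12c_1(\omega_{L/X})$ in $H^2_{dR}(L)$.
\end{lem}

\begin{proof}
In (ii), the bundle $\cV^2\otimes\omega_{L/X}^{-1}$ has a flat connection, which gives (iii). Clearly (iii) gives (i). Assume (i). Let $\sum n_EE$ be the divisor of a rational section of $\omega_{L/X}$, and let $L^\circ$ be its complement. The map $\bigoplus\ZZ E\to H_1(L^\circ,\ZZ)$ which sends $E$ to a small loop has as its kernel the image of $H_2(L,\ZZ)$. So $E\mapsto n_E/2$ extends to a character $H_1(L^\circ,\ZZ)\to\QQ/\ZZ$, and this gives (ii).
\end{proof}

\subsection{Spectral splitting and residues}

The next lemma is a form of the decomposition of Dwork and Robba \cite{DR}.

\begin{lem}\label{lem:split}
Let $N$ be a $p$-adically complete, $p$-torsion-free module over a ring $D$. A decomposition of $N/p$ whose projectors are induced by central elements of $D/p$ lifts uniquely to a decomposition of the $D$-module $N$.
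\end{lem}

\begin{proof}
Let $a\in D$ lift one of these central elements. If $b$ is central modulo $p^j$, then $b^p$ is central modulo $p^{j+1}$. Hence the operators $a^{p^j}$ converge to a $D$-linear idempotent of $N$. This idempotent preserves every direct summand of $N$, which gives the uniqueness.
\end{proof}

Let $\pi$ be finite and $M\in\cC(L)$. Applying the lemma \'etale locally on $U$, we find that the $p$-adic completion satisfies
\begin{equation}\label{eq:abelian}
\widehat M|_U=\pi_*\cK
\end{equation}
for a connection $\cK$ of rank $m$ on the $p$-adic completion of $L_U$.

\begin{proof}[Proof of Theorem \ref{thm:main}, 1)]
We may assume that $\pi$ is finite. Choose a smooth projective compactification $\bar L$ with normal crossings boundary over $R$. Choose $R\to W(k)$, with $k$ algebraically closed and $p\gg0$. Trivialize $\det\cK$ over a dense affine open $\Omega\subset L_{U,k}$. Its connection is then a closed form $\alpha$ on the corresponding formal scheme.

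A map $\gamma:\mathrm{Spec}\,k((t))\to\Omega$ lifts to the $p$-adic completion of $W(k)((t))$. By Taylor's formula, the pullbacks of $\alpha$ under two lifts differ by an exact form. So $\res_\gamma\alpha\in W(k)$ is well defined. Let $E$ be a prime divisor in $\bar L_k\setminus\Omega$. Near a general point of $E$, the completion along $E$ has the form $B[[z]]$, and we may write
\[
\alpha=\sum_{i\in\ZZ}z^i\Bigl(a_i\frac{dz}z+\beta_i\Bigr),\qquad da_i=i\beta_i .
\]
Thus $a_0$ is a constant $a_E\in W(k)$, and each term with $i\neq0$ becomes exact after multiplication by $i$. Hence $\res_\gamma\alpha=a_E(\gamma\cdot E)$ whenever $\gamma$ is centered at a general point of $E$.

If $E$ meets $L_{U,k}$, then $\det\cK$ is nonsingular along $E$, and so $a_E\in\ZZ$. Suppose that $E\subset L_k$ lies over the branch divisor, with ramification index $e$. Restrict $M$ to a general transversal arc $\mathrm{Spf}\,W(k)[[x]]$. The points of $L$ above its center give distinct eigenvalues of the $p$-curvature. Lemma \ref{lem:split} therefore splits off a nonsingular summand belonging to a point of $E$. Over the completion of $W(k)((x))$, this summand is the direct image of $\cK$ under $x=t^e$. In the basis $t^i\kappa_j$, where $0\leq i<e$ and $(\kappa_j)$ is a basis of $\cK$, the trace of its connection has residue $a_E+m(e-1)/2$ modulo $\ZZ$. A change of basis alters this residue by an integer. Therefore
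\begin{equation}\label{eq:residue}
a_E\in m(e-1)/2+\ZZ .
\end{equation}

Let $\Gamma\subset\bar L_k$ be a general complete intersection curve. Lift $\Gamma$ to $W(k)$, and lift the map $\Gamma\cap\Omega\to\Omega$. The residue theorem modulo each $p^j$ gives $\sum_Ea_E(E\cdot\Gamma)=0$. By linear algebra these equations remain true when the coefficients $a_E$ of the boundary components are replaced by suitable rational numbers. The resulting $\QQ$-divisor is numerically trivial by the Hodge index theorem, so a multiple of it is algebraically equivalent to zero \cite[XIII]{SGA6}. By \eqref{eq:residue}, the class $mc_1(\omega_{L/X})$ is then divisible by $2$, modulo torsion, in
$H^2_{et}(L_k,\ZZ_2)\cong H^2(L(\CC),\ZZ)\otimes\ZZ_2$.
For odd $m$ this says that $L$ is unobstructed.
\end{proof}

\section{Formal Quantization and Meromorphic Connections}

From here on $L$ is exact and $\pi$ is finite. We construct the two formal deformations described in the introduction, and we compute their first cohomology. We assume that $\bar X\setminus X$ contains a divisor. Otherwise $f$ is constant, $L$ is the zero section, and the theorem is immediate.

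\subsection{The generic curve}\label{sec:curve}

Embed $\bar X$ in a projective space, and choose a general linear projection $\bar X\dashrightarrow\PP^{n-1}$. Put $F=\CC(\PP^{n-1})$. Let $\bar C$ be the smooth projective curve over $F$ with function field $\CC(X)$. Let $C\subset\bar C$ be the affine part which maps to $X$, and put $Y=C\times_XL$. Since the projection is general, we have the following.

a) Every divisorial component of $\bar X\setminus U$ defines a closed point of $\bar C$.

b) If $n\geq2$, the center meets $\bar X$ transversally in finitely many \emph{base points}. These lie in $U$, the branches of $f$ take distinct values there, and each gives an $F$-point of $C$.

c) Let $c\in C$ be a branch point, with uniformizer $x$. The function $\xi=df/dx$ separates the geometric points of $Y$ above $c$, and $\xi-\xi(y)$ is a uniformizer at each ramified point $y$. Indeed, at a general point of the ramification divisor, $\ker d\pi$ is conormal to the branch divisor, and $C$ is transversal to the latter.

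A prime divisor of $X$ which does not define a point of $C$ will be called \emph{vertical}. It contains a component of a fibre of the projection, and hence a base point. In local computations we replace $F$ by a finite extension without comment.

\subsection{Stationary phase}

Let $y$ be a point above $c$ with ramification index $e\geq2$, and put $t=\xi-\xi(y)$. Then $x=h'(t)$ with $h\in t^{e+1}F[[t]]^\times$, and
\[
f=f(y)+\xi(y)x+(th'-h).
\]
The first two terms only twist everything by an exponential on the base, and we suppress them. If $V$ is a twisted connection, the completed stalk $\cV_y$ carries the nonsingular connection $\nabla=\nabla^V_{d/dt}+h'''/2h''$. Define $\eta=t+v+O(v^2)$ by
$h(\eta)-h(t)-h'(t)(\eta-t)=\frac12h''(t)v^2$, and put
\[
S=\sum_{k\geq0}\lambda^kS_k,\qquad
S_k=\frac{(2k-1)!!}{(h'')^{k}}\,[v^{2k}]\Bigl(\frac{\partial\eta}{\partial v}\sum_j(\eta-t)^j\frac{\nabla^j}{j!}\Bigr).
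\]
As $S_0=1$, this is an automorphism of $\cV_y[t^{-1}][[\lambda]]$. At unramified points we put $S=1$.

\begin{lem}\label{lem:S}
1) We have $SA=BS$ for each row of the table
\[
\begin{array}{c|c}
A&B\\ \hline
h'-\lambda\nabla&h'\\
t&t+\lambda(h'')^{-1/2}\nabla(h'')^{-1/2}\\
\Theta+\lambda(t\nabla+\tfrac12)&\Theta
\end{array}
\]
The right column is the action of $x$, $\lambda\partial_x$ and $\lambda^2\partial_\lambda$ on $\pi_*(V[[\lambda]]e^{f/\lambda})$.

2) Suppose that $h$ and $(\cV_y,\nabla)$ are defined over a complete discrete valuation ring $O$ of mixed characteristic, that $h\in t^{e+1}O[[t]]^\times$, and that $p>e+1$. If $\nabla^p\equiv0\pmod p$, then the coefficients of $\lambda^k$ in $S$ and in $S^{-1}$ have norm at most $p^{-\lfloor k/p\rfloor/2}$. They lower the order in $t$ by at most $(e+1)k$.
\end{lem}

\begin{proof}
1) We may trivialize $(\cV_y,\nabla)$. Then $(h'')^{-1/2}(S\phi)e^{f/\lambda}$ is the formal Gaussian expansion, at the critical point $\eta=t$, of
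\[
(2\pi\lambda)^{-1/2}\int\phi(\eta)\,e^{(x\eta-h(\eta))/\lambda}\,d\eta .
\]
This expansion kills total derivatives, which gives the first row. Differentiation under the integral sign gives the other two.

2) Substituting $v=tv'$ shows that
\begin{equation}\label{eq:Sk}
S_k=(2k-1)!!\;t^{-(e+1)k}\sum_{j\leq2k}b_{kj}\,t^j\frac{\nabla^j}{j!},\qquad b_{kj}\in O[[t]].
\end{equation}
Let $*$ be the anti-involution which fixes $t$ and $\lambda^2\partial_\lambda$ and changes the signs of $\nabla$ and $\lambda$. It fixes all six entries of the table. Hence $S^*S$ commutes with the left column. The first two rows show that it is a scalar series in $\lambda$, and the third shows that it is $1$. So $S^{-1}=S^*$, whose coefficients again have the form \eqref{eq:Sk}.

Now $\nabla^j$ is divisible by $p^{\lfloor j/p\rfloor}$, and $v_p(j!)=\lfloor j/p\rfloor+v_p(\lfloor j/p\rfloor!)$. With $a=\lfloor k/p\rfloor$, the valuation of \eqref{eq:Sk} is therefore at least
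\[
v_p((2k)!)-v_p(k!)-v_p(\lfloor2k/p\rfloor!)=\lfloor2k/p\rfloor-a-v_p(a!)\geq a/2.\qedhere
\]
\end{proof}

An \emph{$L$-lattice} at $c$ is a finite free $F[[x,\lambda]]$-module with an operator $\lambda\nabla_x$, whose reduction modulo $\lambda$ is free over $\cO_Y\otimes F[[x]]$, with $\lambda\nabla_x$ acting as $\xi$. Its \emph{localization} is obtained by inverting $x$ and completing in $\lambda$. By Lemma \ref{lem:S}, $\bigoplus_yS\cV_y[[\lambda]]$ is an $L$-lattice. The next lemma is valid over any extension of $F$.

\begin{lem}\label{lem:lattice}
1) Suppose that the localization of an $L$-lattice is identified with $\pi_*(V[[\lambda]]e^{f/\lambda})$, for a connection $V$ over $\cO_Y\otimes F((x))$. Then $V$ is regular with monodromy $(-1)^{e-1}$ at each $y$, and the lattice is $\bigoplus_yS\cV_y[[\lambda]]$.

2) A horizontal map between the localizations of two $L$-lattices preserves the lattices. Extension classes between $L$-lattices are killed by $\lambda$.
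\end{lem}

\begin{proof}
By c) and the splitting lemma we may treat one point $y$ at a time; there are no maps or extensions between different points. Suppose $e\geq2$. Letting $t$ act as $\lambda\nabla_x$ makes the lattice a free $F[[t,\lambda]]$-module. On it, $(h'(t)-x)/\lambda$ is a nonsingular connection, hence a trivial one. So the lattice is isomorphic to $S\cV^0[[\lambda]]$, with $\cV^0$ trivial.

A horizontal map between two modules of the form $\pi_*(V[[\lambda]]e^{f/\lambda})$ has no components between distinct sheets, because $\lambda\nabla+d(f_i-f_j)$ is injective. It is therefore a power series in $\lambda$ whose coefficients are horizontal maps of the connections $V$. Such maps commute with $S$. This proves 1) and the first claim of 2).

An extension of two lattices is again free over $F[[t,\lambda]]$. The operator $h'(t)-x$ is triangular on it, with $\lambda\partial_t$ on the diagonal. After multiplication by $\lambda$, its off-diagonal entry lies in the image of $\lambda\partial_t$, so the extension splits. For $e=1$ we argue in the same way with the connection $\nabla_x-\xi/\lambda$.
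\end{proof}

\subsection{Algebraic models}

Let $V$ be a twisted connection which is regular at infinity. In the generic fibre of $\pi_*V[[\lambda]]$ we specify a lattice along each prime divisor of $\bar X$ or of $\tilde X$:
\begin{itemize}
\item $\pi_*V[[\lambda]]$, if the divisor meets $U$;
\item $\bigoplus_yS\cV_y[[\lambda]]$, along the branch divisor;
\item $\pi_*\bar V[[\lambda]]$, along the boundary, where $\bar V$ is Deligne's lattice with exponents of real part in $[0,1)$.
\end{itemize}
Modulo $\lambda^N$ these lattices define a reflexive coherent sheaf $Q_N$. We call $Q(V)=\varprojlim Q_N$ the \emph{formal quantization} of $V$.

\begin{lem}\label{lem:flat}
The maps $Q_{N+1}\to Q_N$ are onto at every tame point. On $X$, the sheaf $Q(V)$ is locally free over $\cO_X[[\lambda]]$, and it is stable under $\lambda\nabla+df$ and $\Theta$.
\end{lem}

\begin{proof}
We work analytically, in the notation of Definition \ref{def:tame}. The sheaf $Q_N$ consists of the $G$-invariants of the sheaf defined by the same recipe on $\Delta$. The latter is a direct sum over $a$, so it suffices to treat one $L_a$.

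Choose a generating function $\Phi(w,t)$ for $L_a$. This means that the equations $\partial_t\Phi=0$ cut out a copy of $L_a$ transversally, and that $\Phi$ restricts to $\phi_a$ there. Consider the cokernel of $\lambda d_t+d_t\Phi\wedge$ in forms of top degree in $t$. Modulo $\lambda$ this complex is the Koszul complex of a regular sequence. So the cokernel is free over $\cO_\Delta[[\lambda]]$, with reduction $\cO_{L_a}$.

Let $J$ be the Hessian of $\Phi$ in $t$; its divisor is the ramification divisor. Gaussian expansion embeds the cokernel in $\pi_*(J^{-1/2}\cO_{L_a}[1/J][[\lambda]]e^{\phi_a/\lambda})$. The image is stable under $\lambda\partial_w$ and $\lambda^2\partial_\lambda$. Let $b_i(\lambda)$ be a basis of it. By the chain rule, the $b_i(\varrho_a\lambda)$ span a free module $\mathcal B$ which is stable under $\lambda\nabla+df$ on $\Delta^*$.

By condition b), the connection $V$ on $L_a$ is $J^{-1/2}\pi^*N_a$, for a regular connection $N_a$ on $\Delta^*$. Let $\bar N_a$ be its Deligne lattice. Along the branch divisor, the free module $\bar N_a\otimes\mathcal B$ is the prescribed lattice by Lemma \ref{lem:lattice}. Along every other divisor $J$ is a unit, and the same is clear. This proves the first claim. At a point of $X$ we take $l=0$ and $\varrho_a=1$, and obtain the second.
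\end{proof}

\begin{rem}\label{rem:monodromy}
Taking $V=J^{-1/2}\cO$ locally, we get a nonsingular deformation of $\cO_L$ which differs from $\pi_*e^{f/\lambda}$ by the form $-\frac12d\log J$. So Dodd's monodromy divisor \cite[Definition 2.18]{Do} is half of the ramification divisor. His unobstructedness is thus condition (ii) of Lemma \ref{lem:obstruction}. By \cite[Lemma 2.20, Corollary 2.24]{Do}, it is unchanged by the reduction of Lemma \ref{lem:finite}. This is the usual half-form correction, and we claim no novelty for it.
\end{rem}

An \emph{algebraic model} of $V$ is a reflexive coherent sheaf $\cE$ on $\bar X_{\CC[[\lambda]]}$ whose $\lambda$-adic completion is identified with $Q(V)$ outside codimension two. Such a sheaf is the kernel of a map between sums of line bundles. So its formal sections extend across codimension two, and global formal sections are algebraic. It follows that $\cE$ is unique and functorial, that its completion equals $Q(V)$ on all of $X$, and that it inherits the operators of Lemma \ref{lem:flat}. Thus
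\[
M_0(V)=\cE[\lambda^{-1}]|_X
\]
is a connection on $X_{\CC((\lambda))}$, with a compatible action of $\partial_\lambda$.

\begin{prop}\label{prop:model}
If $L$ is tame, every twisted connection which is regular at infinity has an algebraic model.
\end{prop}

\begin{proof}
This is Grothendieck's algebraization argument; compare \cite{KV}. Let $j:\Omega\to\tilde X$ be an open set of tame points whose complement has codimension at least three. Since $Q_1$ is reflexive, $R^1j_*Q_1$ is coherent \cite[VIII, 2.3]{SGA2}. Hence $\bigoplus_{d\geq0}H^1(\Omega,Q_1(d))$ is a noetherian module over the homogeneous coordinate ring.

The sequences $0\to Q_1\to Q_{N+1}\to Q_N\to0$ on $\Omega$ give connecting maps $\delta_N$ with values in this module. They satisfy $\delta_{N+1}\lambda=\delta_N$, so their images increase. Let them stabilize at $N_0$. For $N>N_0$, any section of $Q_N(d)$ then lifts to $Q_{N+1}(d)$ after a correction divisible by $\lambda^{N-N_0}$. Iterating, we see that every section of $Q_{N_0+1}(d)$ agrees modulo $\lambda$ with a section of $Q(V)(d)$.

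For large $d$ we thus obtain a surjection $\cO(-d)^a[[\lambda]]\to Q(V)$ on $\Omega$. Its kernel is $\lambda$-flat with reflexive reduction, so the argument applies to it again. This presents $Q(V)|_\Omega$ by a matrix with entries in $H^0(\tilde X,\cO(d'))[[\lambda]]$. Take the cokernel of this matrix on $\tilde X_{\CC[[\lambda]]}$, push it forward to $\bar X_{\CC[[\lambda]]}$, and pass to the reflexive hull.
\end{proof}

\subsection{Subspaces of Laurent series}\label{sec:subspace}

Let $F_\infty$ be the product of the local fields of $\bar C$ at the points of $\bar C\setminus C$, and write $w$ for a uniformizer. We treat two cases together. In each of them we have a vector bundle $\cE_0$ on $C$, and we put $W_0=\Gamma(C,\cE_0)$ and $\cH=W_0\otimes_{\cO(C)}F_\infty$.

\emph{Case 0.} Here $L$ is weakly separated, and $V\in\cT(L)$ has an algebraic model. Put $\eps=\lambda$ and $\cE_0=\pi_*\cV$. Then $\cH=\pi_*V_\infty$, where $V_\infty=V\otimes F_\infty$. Let
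\[
\widehat W=\Gamma(C,Q(V))\subset\cH[[\eps]].
\]

\emph{Case 1.} Here $L$ is separated and $M\in\cC(L)$. Put $\eps=\lambda-1$ and $\cE_0=M$. By Lemma \ref{lem:turrittin}, the exponential factors of $M$ at infinity are the polar parts of the $f_i$. These are distinct, so the formal decomposition is indexed by the sheets of $L$. It reads $\cH=\pi_*(V_\infty e^f)$, where $V_\infty$ is regular of rank $m$. The same lemma shows that, modulo $p\gg0$, it is the eigenspace decomposition of the $p$-curvature. Hence $V_\infty$ has $p$-curvature zero. Now $f$ acts on $\cH$, and we let
\[
\widehat W=e^{(1-1/\lambda)f}\,W_0[[\eps]]\subset\cH[[\eps]].
\]

In both cases $\widehat W$ is a flat deformation of $W_0$. It is stable under $\cO(C)$, under $\Theta$, and under $\lambda\nabla+df$. Here $\nabla$ is the connection of $V_\infty$ in all $n$ directions.

By Riemann--Roch, there is an $F$-linear complement $\cH_+$ of $W_0$ in $\cH$ which lies between two lattices. Choose a basis $(s_a)$ of $W_0$ and a topological basis $(t_b)$ of $\cH_+$. Then $\widehat W$ is the graph of a map
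\[
u(s_a)=\sum_bu_{ab}t_b,\qquad u_{ab}\in\eps F[[\eps]].
\]
We call the $u_{ab}$ the \emph{coordinates} of $\widehat W$.

Put $\KK=F((\eps))$. For an $F$-algebra $A\subset\KK$ containing the coordinates, let $\cH_A$ be the corresponding space of Laurent series in $w$ with coefficients in $A$. Let $W_A\subset\cH_A$ be the $A$-span of the elements $s_a+u(s_a)$. Together with a constant lattice at infinity, $\widehat W$ defines a formal vector bundle on $\bar C$. This bundle is algebraic, and $W_{F[[\eps]]}$ is its module of sections over $C$. By descent, if $A$ is a field containing $\lambda$, then $W_A=W_\KK\cap\cH_A$ is a connection on $C_A$, with formal expansion $\cH_A$ at infinity.

\subsection{Cohomology}

Let $\widehat W,\widehat W'$ belong to the same case. Put $\cN=\Hom_\cO(W_{F[[\eps]]},W'_{F[[\eps]]})$, and let $\widehat\cN$ be its completion. Their de Rham cohomology is taken along $C$, relative to $F[[\eps]]$. After inverting $\eps$ it is a differential module over $\KK$, by means of $\lambda^{-2}\Theta$.

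\begin{lem}\label{lem:infinity}
The module $\Hom_\cD(W_\KK,\cH'_\KK)$ is quasi-unipotent. So is the kernel of
$H^1(\cN)[\eps^{-1}]\to H^1(\widehat\cN)[\eps^{-1}]$.
If $L$ is separated, this kernel is zero.
\end{lem}

\begin{proof}
After a finite extension of $F_\infty$, the module $\Hom(\cH,\cH')$ is a sum of blocks $Ne^{g/\lambda}$, with $N$ regular and $g=f_i-f_j$. If $g$ has a pole, the block has no horizontal sections. Otherwise $g$ vanishes at $w=0$, and the horizontal sections are $e^{-g/\lambda}N^\nabla\otimes\KK$. This is a trivial differential module, and the first claim follows.

The kernel in the second claim is a quotient of $H^0(\widehat\cN/\cN)[\eps^{-1}]$. Now $\cN$ consists of the elements of $\widehat\cN$ whose coefficients have bounded pole order in $w$. So it suffices to study the solutions $\phi\in N[[\eps]]$ of $(\lambda\nabla+dg)\phi\equiv0$, modulo series of bounded pole order. Measure pole orders by a logarithmic lattice in $N$.

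Suppose that $g$ has a pole, and consider the first coefficient of $\phi$ whose pole order exceeds a large bound. The term $\phi\,dg$ produces a pole from it which cannot cancel. So $\phi\equiv0$. The same is true if $g=0$, since $w\nabla_w$ preserves every sufficiently large pole order. This settles the separated case.

Suppose finally that $g\neq0$ has a zero. Then we are in Case 0, and the local monodromies are finite. We may assume that $N$ is trivial and that $g=w^a$. Writing $\phi=\sum\phi_jw^j$, the equation reads $\lambda j\phi_j+a\phi_{j-a}=0$ for $j\ll0$. Its solutions have a basis of the form $\sum_{k\geq0}c_{jk}\lambda^kw^{j-ak}$, for $-a\leq j<0$. On them $\lambda^{-1}\Theta$ acts as $\lambda\partial_\lambda+a^{-1}w\partial_w$, with the rational eigenvalues $j/a$.
\end{proof}

\begin{prop}\label{prop:ext}
In Case 0, put $\mathsf E=\Ext^1(M_0(V),M_0(V'))$. There is a horizontal map
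\[
\delta:\mathsf E\to H^1_{dR}(L,\sHom(V,V'))((\lambda))
\]
whose kernel maps to zero in $H^1(\widehat\cN)[\lambda^{-1}]$. If $L$ is separated, then $\delta$ is injective.
\end{prop}

\begin{proof}
Let $U_1\subset U$ be an affine open subset. Over $U_1$, the de Rham complex of $\sHom(Q(V),Q(V'))$ is the sum of a diagonal and an off-diagonal part. The latter is acyclic, because the forms $d(f_i-f_j)$ have no zeros. The former gives a map from $\mathsf E$ to $H^1_{dR}(L_{U_1},\sHom(V,V'))((\lambda))$. By varying $U_1$, we see that the resulting classes have no residues along divisors which meet $L_U$. By Lemma \ref{lem:lattice}, 2) they have none along the remaining divisors. So they come from unique classes on $L$, and this defines $\delta$.

If $\delta$ kills a class, then a multiple of it by a power of $\lambda$ splits formally over each $U_1$. Two splittings differ by a horizontal section, and such sections extend over $U$. So one splitting extends over all of $U$. By Lemma \ref{lem:lattice}, 2), it extends over the branch points of $C$ after a further multiplication by $\lambda$. Thus the class vanishes in $H^1(\widehat\cN)[\lambda^{-1}]$.

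In view of Lemma \ref{lem:infinity}, it remains to show that restriction of $\Ext^1$ to $C$ is injective. We may assume $n\geq2$. Let $N$ be a connection on $X_{\CC((\lambda))}$, and put $F_1=\CC((\lambda))(\PP^{n-1})$. Evaluation at a base point $x_0$ embeds $H^0_{dR}(C_{F_1},N)$ in $N_{x_0}\otimes F_1$, compatibly with the derivations of $F_1$. The target is a trivial connection, hence so is the source. Therefore $H^0_{dR}(C_{F_1},N)=H^0_{dR}(X,N)\otimes F_1$. Applying this to sheaves of homomorphisms, we see that an extension which splits on $C$ splits on $X$.
\end{proof}

\section{Some $p$-adic Estimates}

This chapter is devoted to the proof of

\begin{thm}\label{thm:rational}
In Cases 0 and 1, the coordinates $u_{ab}$ lie in $F(\lambda)$. At each closed point of $\Aff^1_F$, the orders of their poles are bounded independently of $a$ and $b$.
\end{thm}

\subsection{Meromorphic continuation}

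In this chapter we let $R$ be a finitely generated subring of a finite extension of $F$. We take it so large that the curves, their special points, the decomposition $\cH=W_0\oplus\cH_+$, the action of $f$, and suitably chosen bases are defined over $R$. In Case 1 this uses Lemma \ref{lem:turrittin}. Let $O$ be the completion of $R$ at a minimal prime above $p$. Let $\kappa$ be its residue field, and put $\rho=p^{1/(3p)}$.

\begin{prop}\label{prop:padic}
For $p\gg0$, all the $u_{ab}$ lie in $O[[\eps]]$. There is a series $\tau$ with $\tau(0)=1$ such that $\tau$ and all the $\tau u_{ab}$ converge for $|\eps|\leq\rho$.
\end{prop}

\begin{proof}
In this proof all modules are taken over $O$ and are $p$-adically completed. Let $C^\circ\subset C$ be the complement of the branch points. Let $\Lambda$ be the sum of the completed stalks of $\cE_0$ at these points. Put $N=\Lambda[1/x]$, and let $\pr:N\to P=N/\Lambda$ be the projection. Each $b\in P$ is the principal part of a unique section $\Pi b$ over $C^\circ$ whose expansion at infinity lies in $\cH_+$. Thus $\Gamma(C^\circ,\cE_0)=W_0\oplus\Pi P$.

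\emph{Step 1: the local structure in Case 1.} By Lemma \ref{lem:split}, the stalk of $M$ at a branch point is a sum of modules $M_y$ over $O[[x]]$. Let $y$ be ramified, and let $t$ act on $M_y$ as $\nabla_x-\xi(y)$. The center acts on $M_y/p$ through the completed local ring $\kappa[[t^p]]$ of $Y^{(1)}$, in which $x^p=h'(t)^p$. Over this ring, $M_y/p$ is torsion free of rank $pm$. So $M_y$ is a free $O[[t]]$-module of rank $m$. Call it $\cV_y$, and give it the connection $\nabla=h'(t)-x$. Jacobson's formula gives
\[
\nabla^p\equiv h'(t)^p+\partial_t^{p}h-x^p\equiv0\pmod p .
\]
Hence Lemma \ref{lem:S} applies, and $S(\lambda)^{\pm1}$ converges for $|\lambda|\leq\rho$.

We have $M_y[1/x]=\cV_y[1/t]$, as one checks modulo $p$. By the first two rows of the table, $S(1)$ identifies this connection with $\pi_*((h'')^{-1/2}\cV_y[1/t]e^f)$. We make this identification. Then $M_y$ becomes $S(1)\cV_y$, and $f$ acts on $N$. The function $f$ also acts on $\Gamma(C^\circ,M)$, by \eqref{eq:abelian}, and on $\cH$. By the uniqueness in Lemma \ref{lem:split}, these three actions are compatible.

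\emph{Step 2: a linear equation for $u$.} Put $G=S(\eps)$ in Case 0, and $G=S(1+\eps)S(1)^{-1}$ in Case 1. By Lemma \ref{lem:S}, $G$ and $G^{-1}$ are series of integral operators on $N$. They have constant term $1$, and they converge for $|\eps|\leq\rho$. Consider
\[
W^{(p)}=\{s\in\Gamma(C^\circ,\cE_0)[[\eps]]:\ \pr G^{-1}s=0\}.
\]
The operator $A=\pr G^{-1}\Pi$ is congruent to $1$ modulo $\eps$. So the image of $W^{(p)}$ in $\cH[[\eps]]$ is the graph of the integral map
\begin{equation}\label{eq:u}
-\Pi A^{-1}\pr G^{-1}|_{W_0}.
\end{equation}
We claim that this map is $u$. In Case 0 this is the definition of $\widehat W$.

In Case 1, the third row of the table shows that $G\Lambda[[\eps]]$ is stable under $\Theta$. So $W^{(p)}$ is stable under $\partial_\eps-f/\lambda^2$. Write $f/\lambda^2$ in blocks $F_{ij}$ with respect to $W_0\oplus\cH_+$. Stability of a graph amounts to the Riccati equation
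\[
u'=F_{21}+F_{22}u-u(F_{11}+F_{12}u).
\]
Together with $u(0)=0$, this equation determines the coefficients of $u$ recursively. Since $\widehat W$ is stable too, the claim follows. In particular $u_{ab}\in O[[\eps]]$.

\emph{Step 3: inverting $A$.} Put $A'=\pr G\Pi$. Then
\[
AA'=1-\Gamma,\qquad\Gamma=\pr G^{-1}(1-\Pi\pr)G\Pi,\qquad\Gamma(0)=0 .
\]
The operator $1-\Pi\pr$ takes values in $\Lambda$. Modulo $p^j$, the operators $S^{\pm1}$ lower the order in $t$ by a bounded amount. So each coefficient of $\pr G^{-1}|_\Lambda$ has finitely generated image modulo $p^j$, and is therefore a limit of operators of finite rank.

We can thus write $\Gamma=\Gamma_1+\Gamma_2$, with both terms vanishing at $\eps=0$, where $\Gamma_1$ is a polynomial with values in a finite dimensional subspace and $\Gamma_2$ has norm less than $1$ on $|\eps|\leq\rho$. Then
\[
1-\Gamma=\bigl(1-\Gamma_1(1-\Gamma_2)^{-1}\bigr)(1-\Gamma_2).
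\]
Let $\tau$ be the determinant of the first factor on that subspace. By Cramer's rule, $\tau(1-\Gamma)^{-1}$ converges for $|\eps|\leq\rho$. Since $A^{-1}=A'(1-\Gamma)^{-1}$, the result follows from \eqref{eq:u}.
\end{proof}

\subsection{The linearized equation}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Let $K\subset\KK$ be the field generated over $F(\lambda)$ by the coordinates. It is stable under $\partial_\lambda$, because $W_\KK$ is stable under $\Theta$. By Propositions \ref{prop:padic} and \ref{prop:criterion}, rationality will follow once we show that
\[
\mathfrak D=\Der_{F(\lambda)}(K,\KK),
\]
with the connection $[\partial_\lambda,\cdot\,]$, is quasi-unipotent.

Apply $\chi\in\mathfrak D$ to the coefficients of the elements of $W_K$. This gives a $\cD$-linear map $W_\KK\to\cH_\KK/W_\KK$, which sends $s_a+u(s_a)$ to $\sum\chi(u_{ab})t_b$. So $\mathfrak D$ embeds horizontally in the middle term of the exact sequence
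\[
\Hom_\cD(W_\KK,\cH_\KK)\to\Hom_\cD(W_\KK,\cH_\KK/W_\KK)\to H^1(\cN)[\eps^{-1}].
\]
The left term is quasi-unipotent by Lemma \ref{lem:infinity}. It remains to treat the image of $\mathfrak D$ in the right term.

In Case 1, the same lemma embeds the right term in
$H^1(\widehat\cN)[\eps^{-1}]=H^1_{dR}(C,\mathcal End\,M)((\eps))$,
which is a trivial differential module.

In Case 0, extend $\chi$ to a derivation of $\KK$. Up to sign, its image is the class of the first order deformation of $W_\KK$ obtained by moving the scalars along $\chi$. Since $W_\KK$ is pulled back from $M_0(V)$, this class lies in the image of $\mathsf E\otimes_{\CC((\lambda))}\KK$. By Proposition \ref{prop:ext}, the image of $\ker\delta\otimes\KK$ lies in the kernel of Lemma \ref{lem:infinity}, while $\mathsf E/\ker\delta$ is trivial. So the image of $\mathsf E\otimes\KK$ is quasi-unipotent, as required.

Finally, any pole of any $u_{ab}$ is algebraic over the fraction field of $R$. It therefore lies in the unit disc for some large $p$. The order of vanishing of $\tau$ at this point bounds the poles of all the coordinates there.
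\end{proof}

\section{Quantizations of $L$}

We now turn the subspace $W_{F(\lambda)}$ into a connection on $X\times\Gm$. Its specializations at $\lambda=1$ and $\lambda=0$ give the two functors. Let $\cT^{alg}(L)\subset\cT(L)$ be the full subcategory of objects which have an algebraic model.

\begin{thm}\label{thm:equivalence}
If $L$ is weakly separated, there is a faithful functor $\mathsf Q:\cT^{alg}(L)\to\cC(L)$ which takes rank to multiplicity. If $L$ is separated, it is an equivalence.
\end{thm}

\subsection{The connection on $X\times\Gm$}

The space $W_{F(\lambda)}$ is stable under $\lambda\nabla+df$ and $\Theta$. So it defines a flat connection $\bM$ over the function field of $X\times\Gm$.

\begin{lem}\label{lem:support}
For $p\gg0$, the $p$-curvature of $\bM$ is semisimple. Its eigenvalues are the Frobenius twists of the forms $d(f_i/\lambda)$, each with multiplicity $m=\mathrm{rk}\,V_\infty$.
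\end{lem}

\begin{proof}
Choose a generic basis of $\cE_0$ among the $s_a$, and use the elements $s_a+u(s_a)$ as a basis of $\bM$. Their expansions at a point at infinity form a matrix over $O[[\eps]]((w))$. This matrix is invertible modulo $(p,\eps)$, and it intertwines $\bM$ with $\pi_*(V_\infty e^{f/\lambda})$. Reduce modulo $p$, and recall that $V_\infty$ has $p$-curvature zero.
\end{proof}

\begin{lem}\label{lem:extend}
1) The completion of $\bM$ at the generic point of $\{\lambda=0\}$ is $\pi_*(V((\lambda))e^{f/\lambda})$, for a connection $V$ over $\CC(L)$ with $V\otimes F_\infty=V_\infty$. In Case 0 this is the given $V$.

2) $\bM$ extends to a connection on $X\times\Gm$. In Case 1 its fibre at $\lambda=1$ is $M$.
\end{lem}

\begin{proof}
Let $a$ be a closed point of $\Aff^1_F$. By Theorem \ref{thm:rational}, we have $W_{F(\lambda)}\subset\cH_{F(a)}((\lambda-a))$. So, after we extend the constants from $F(a)(C)$ to $F(a)\otimes F_\infty$, the completion of $\bM$ along $\lambda=a$ becomes $\pi_*(V_\infty((\lambda-a))e^{f/\lambda})$. The space of formal solutions of a linear differential equation in $\lambda$ commutes with extension of constants. For $a=0$ this gives 1), with $V=\ker(\lambda^2\nabla_\lambda+f)$. For $a\neq0$ it gives a basis of solutions of $\nabla_\lambda$, and so $\bM$ is nonsingular along $C\times\{a\}$. In Case 1, the fibre at $a=1$ is generically $M$ by construction.

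The connection $\bM$ is also nonsingular at the closed points of $C_{F(\lambda)}$. The only remaining divisors of $X\times\Gm$ are of the form $Z\times\Gm$, with $Z$ vertical. Along them $\bM$ is regular, by Lemmas \ref{lem:support} and \ref{lem:turrittin}. In Case 1 the monodromy around $Z\times\Gm$ is trivial, since it can be computed at $\lambda=1$.

In Case 0, consider the local ring of $X\times\Aff^1$ at $Z\times\{0\}$. Extend $\bM$ to a free module over it, using Deligne's lattice along $Z$ and $\pi_*V[[\lambda]]$ along $\lambda=0$. Since $Z$ contains a base point, the $f_i$ are distinct at its generic point. So the completion of our module splits according to the eigenvalues of $\Theta$. On each summand $\lambda^2\nabla_\lambda+f$ is divisible by $\lambda^2$, because this is so generically. The completion is therefore $\pi_*V_0[[\lambda]]$, for a logarithmic lattice $V_0\subset V$ whose residue is that of $\bM$. It follows that $V_0$ is Deligne's lattice. Since $V$ is nonsingular over $Z$, the residue is zero.

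In both cases $\bM$ is thus nonsingular in codimension one, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
For $V\in\cT^{alg}(L)$, put $\mathsf Q(V)=\bM|_{\lambda=1}$. By Lemma \ref{lem:support}, this is an object of $\cC(L)$ of multiplicity $\mathrm{rk}\,V$. The pair $(V_\infty,W_{F(\lambda)})$ is functorial in $V$, and a morphism is determined by its effect on $V_\infty$. So $\mathsf Q$ is a faithful functor.

Now let $L$ be separated. Start from $M\in\cC(L)$, and let $\mu(M)$ be the connection $V$ of Lemma \ref{lem:extend}. We must show that it lies in $\cT^{alg}(L)$. Extend $\bM$ to a reflexive sheaf $\cE$ on $\bar X\times\Aff^1$. Along $\lambda=0$ we use $\pi_*V[[\lambda]]$, and along the boundary we use the lattice of $\cH_{F(\lambda)}$ given by Deligne's lattice in $V_\infty$. This sheaf is locally free in codimension two.

Along a divisor of $X$ which meets $U$, the completion of $\cE$ splits according to the eigenvalues of $\lambda\nabla$. As in the previous proof it is $\pi_*V_0[[\lambda]]$, where the lattice $V_0\subset V$ is now nonsingular. Along a branch divisor, $\cE/\lambda$ is a torsion free module on $L$, so the completion is an $L$-lattice. By Lemma \ref{lem:lattice}, $V$ is a twisted connection, and the completion of $\cE$ has the lattices prescribed for $Q(V)$ along all divisors of $X$.

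The $\lambda$-adic splitting at the generic point only involves division by the differences $f_i-f_j$. So it can be reduced modulo $p\gg0$. On each summand, $\nabla-df/\lambda$ has no pole at $\lambda=0$, and it has $p$-curvature zero by Lemma \ref{lem:support}. Its reduction modulo $\lambda$ is $V$. Hence $V\in\cT(L)$.

The elements of $W_{F(\lambda)}$ have bounded poles at infinity. So $W_{F(\lambda)}\otimes F((\lambda))$ is contained in the connection on $C_{F((\lambda))}$ which \S\ref{sec:subspace} attaches to $Q(V)$. The two have the same rank, so they are equal. The boundary lattices agree by our choice. Therefore $\cE$ gives an algebraic model of $V$, and $V$ has the same pair $(V_\infty,W_{F(\lambda)})$ as $M$. It follows that $\mathsf Q\mu(M)\cong M$.

Conversely, start from $V$ and put $M=\mathsf Q(V)$. Complete the sections of $\bM$ over $C$ at $\lambda=1$. The result is a submodule of $\cH[[\lambda-1]]$ which is generated by its $\Theta$-horizontal elements. So it equals $e^{(1-1/\lambda)f}\Gamma(C,M)[[\lambda-1]]$, and $M\otimes F_\infty=\pi_*(V_\infty e^f)$. Thus $M$ has the same pair as $V$, and $\mu\mathsf Q(V)\cong V$. Both isomorphisms are natural, since they induce the identity on $V_\infty$.
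\end{proof}

\subsection{Ext groups and the torsor structure}

To pass from generic $\lambda$ to $\lambda=1$ we need one more fact.

\begin{lem}\label{lem:fourier}
Let $\bM,\bM'$ be as above. The groups $\Ext^i(\bM|_\lambda,\bM'|_\lambda)$ are the fibres of a connection on $\Gm$ which is regular at $\lambda=\infty$.
\end{lem}

\begin{proof}
Put $s=1/\lambda$ and $\mathbf N=\sHom(\bM,\bM')$, and let $j:X\times\Gm\to X\times\Aff^1_s$ be the inclusion. The eigenvalues of the $p$-curvature of $\mathbf N$ are the twists of the forms $d(sg)$, with $g=f_i-f_j$. By Lemma \ref{lem:turrittin}, $\mathbf N$ is regular along $s=0$. So $j_*\mathbf N$ is generated by a coherent lattice which is stable under vector fields on $X$.

Modulo $p$, the characteristic polynomials of the operators $\partial_{x_i}^p$ are central elements which kill this lattice. Hence they kill the module which it generates. Writing $\xi$ for the cotangent coordinates of $X$, we see that the $p$-support of $j_*\mathbf N$ lies in the twist of
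\[
\{(x,s;\,s\,dg,\,g)\}\ \cup\ \{s=0,\ \xi=0\}.
\]
The partial Fourier transform in $s$ turns this set into a conic Lagrangian subset $\Sigma$ of $T^*(X\times\Aff^1)$.

A simple subquotient of the transform of $j_*\mathbf N$ is the intermediate extension of a connection on a smooth subvariety $Z$. Over a dense open subset of $Z$, the set $\Sigma$ lies in the conormal bundle. So this connection has nilpotent $p$-curvature, and it is regular by Katz's theorem. Thus $j_*\mathbf N$ is the Fourier transform of a regular holonomic module. Its direct image to $\Aff^1_s$ is then the Fourier transform of a regular holonomic complex. Such a transform is smooth on $\Gm$ and regular at $s=0$ \cite{Ma2}. Base change identifies its fibres.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, 2)--4)]
If $L$ is tame, then $\cT^{alg}(L)=\cT(L)$ by Proposition \ref{prop:model}. So all the assertions about functors follow from Theorem \ref{thm:equivalence}. The criterion in 2) then follows from part 1) and Lemma \ref{lem:obstruction}.

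Let $L$ be separated, and put $V=\mu M$ and $V'=\mu M'$. Consider the connection of Lemma \ref{lem:fourier} for $i=1$. Its completion at $\lambda=0$ is $\mathsf E$, which embeds in a trivial module by Proposition \ref{prop:ext}. So this connection extends to $\Aff^1$ and is regular at infinity. It is therefore trivial. On horizontal sections, $\delta$ gives the injection in 3).

Suppose that $L$ is also tame. A class in $H^1_{dR}(L,\sHom(V,V'))$ is an extension of twisted connections, and it is regular at infinity. By Proposition \ref{prop:model} it has an algebraic model. This gives a class in $\mathsf E$ which $\delta$ maps to the given class. So $\delta$ is onto.

Finally, an object of rank one in $\cT(L)$ is unique up to tensoring with a connection of finite order on $L$. This gives the torsor structure. A nonzero subconnection of an object of $\cC(L)$ again lies in $\cC(L)$, so modules of multiplicity one are irreducible.
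\end{proof}

\begin{rem}
The same argument for $i=0$ shows that every morphism $\bM|_{\lambda=1}\to\bM'|_{\lambda=1}$ extends uniquely to a morphism $\bM\to\bM'$. It applies even if $\bM$ and $\bM'$ come from different projections. So $\mu$ does not depend on the choices made in \S\ref{sec:curve}.
\end{rem}

\section{Applications}

We first verify the hypotheses for homogeneous Lagrangians. Then we show that neither kind of condition at infinity can be dropped.

\subsection{Homogeneous Lagrangians}

\begin{prop}\label{prop:homogeneous}
Let $Z$ be a smooth projective variety of dimension at least two. Let $X$ be the complement of the zero section in the dual of an ample line bundle on $Z$. Let $L\subset T^*X$ be a smooth exact Lagrangian, finite over $X$. Suppose that the action of $\Gm$ lifts to $L$, and that $f$ is homogeneous of degree $k>0$. Then $L$ is separated and tame.
\end{prop}

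\begin{proof}
Let $\bar X=\tilde X$ be the projective cone. Its vertex has codimension at least three. Near the divisor at infinity $\{w=0\}$ we have $L=L_0\times\Gm$ and $f=w^{-k}f_0$, with $L_0$ finite over an open subset of $Z$. The branches of $f_0$ are distinct, so $L$ is separated.

Since $L$ is embedded, the one-jet of $f_0$ embeds $L_0$ in $T^*Z\times\Aff^1$. As $df_0$ is the pullback of the canonical form, the map $L_0\to T^*Z$ is an immersion. In Definition \ref{def:tame} we may therefore take for the $L_a$ the germs of $L_0$, times the zero section in the variable $w$, with $q_a=0$ and $\varrho_a=w^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:legendrian}]
After a general linear symplectomorphism, $L$ is finite over $\Aff^n$. It is exact, with $f=\frac12\sum x_i\xi_i$. Apply the proposition to $X=\Aff^n\setminus\{0\}$. Connections extend uniquely across the origin, and the $p$-support of the extension is the closure of the $p$-support.
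\end{proof}

Smooth Legendrian varieties exist in abundance in every dimension \cite{Bu}.

\subsection{The conditions at infinity}

\begin{prop}\label{prop:curves}
Let $X$ be an affine curve, let $L$ be smooth, exact and finite over $X$, and let $M\in\cC(L)$ have multiplicity one. Then
\[
\dim\Ext^1(M,M)=\dim H^1_{dR}(L)+\sum\max\bigl(0,\ \mathrm{ord}_w\,w\partial_w(f_i-f_j)\bigr),
\]
where the sum runs over the punctures and the ordered pairs $i\neq j$. In particular, the two dimensions agree iff $L$ is separated.
\end{prop}

\begin{proof}
Denote these orders by $v_{ij}$. The discriminant $\prod_{i\neq j}d(f_i-f_j)$ is a meromorphic section of $\Omega^1_{\bar X}(\log)^{\otimes r(r-1)}$. Since $L$ is smooth, its zeros on $X$ count the ramification of $\pi$. The Riemann--Hurwitz formula therefore gives $\chi(L)=r^2\chi(X)+\sum v_{ij}$.

By Lemma \ref{lem:turrittin} and Deligne's index formula,
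$\chi(X,\mathcal End\,M)=r^2\chi(X)+\sum\min(0,v_{ij})$.
Now subtract, using that $M$ is irreducible. The last claim holds because $v_{ij}>0$ exactly when $f_i-f_j$ has no pole.
\end{proof}

\begin{example}
The curve $L=\{x\xi^2=1\}\subset T^*\Gm$ has $f=2\sqrt x$. It is weakly separated but not separated. For $a,b\in\QQ$, consider the Bessel module generated by $v$ with $(x\partial-a)(x\partial-b)v=xv$. Iterating this relation $p$ times gives $x^pv=x^{2p}\partial^{2p}v$. So all these modules lie in $\cC(L)$, with multiplicity one. They depend on the unordered pair $\{a,b\}$ modulo $\ZZ$, whereas $\pi^*=\QQ/\ZZ$ accounts for only one parameter. In agreement with the proposition, $\Ext^1(M,M)$ has dimension two.
\end{example}

The last example, like those of \cite{KF}, shows that topological conditions on $L$ cannot guarantee existence. It locates the failure at a single point of codimension two.

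\begin{example}\label{ex:umbrella}
Let $X=\Aff^2\setminus\{0\}$, with coordinates $(x,s)$. Let $L\cong\Aff^2\setminus\{0\}$ be the image of the closed embedding
\[
(t,s)\mapsto(t^2,\,s;\ st,\,\tfrac23t^3).
\]
It is exact, with $f=\frac23st^3$. It is separated with respect to $\bar X=\PP^2$, and $H_1(L,\ZZ)=H_2(L,\ZZ)=0$. We claim that $\cC(L)=0$.

Let $M$ be a nonzero object. Pull it back under $x=\zeta\sigma^{-2}$, $s=\sigma^3$, so that $f=\frac23\zeta^{3/2}$. The curve $\{\xi^2=\zeta\}$ is separated and simply connected. By Theorem \ref{thm:main}, the restriction of $M$ to each line $\sigma=\mathrm{const}$ is therefore a sum of Airy modules. So the pullback is the exterior product of the Airy module with a connection on $\Gm$.

Consider the three spaces of solutions which decay along the rays $\arg\zeta=0,\pm2\pi/3$. They are distinct, and they are preserved by parallel transport in $\sigma$. A loop around $s=0$ multiplies $\zeta$ by $e^{4\pi i/3}$, so its monodromy permutes the three spaces cyclically. This is impossible, because $X$ is simply connected.
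\end{example}

\section{Appendix}

We collect two variants of known results, in the form in which they were used above.

\subsection{Exponential factors and $p$-curvature}

The argument is that of Katz \cite[\S13]{Ka}; compare \cite[\S7.1]{Do}.

\begin{lem}\label{lem:turrittin}
Let $N$ be a connection over a complex function field, and let $w$ be a uniformizer at a divisor. Suppose that, for $p\gg0$, the eigenvalues of the $p$-curvature are the twists of $d\phi_1,\dots,d\phi_l$, for algebraic functions $\phi_i$. Then the exponential factors of $N$ along the divisor are the polar parts of the $\phi_i$.

The decomposition by exponential factors is defined over $R((w^{1/d}))$, for some $d$ and some finitely generated ring $R$. Modulo $p$, it groups the eigenvalues according to the polar parts of the $\phi_i$.
\end{lem}

\begin{proof}
Apply the Levelt--Turrittin theorem and truncate the gauge transformation. We get an algebraic basis in which $w\nabla_w=w\partial_w+\mathrm{diag}(w\partial_wq_j)+B$, with $B$ holomorphic and with the $q_j$ purely polar. The expansion of $B$ has coefficients in a finitely generated ring $R$.

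The blocks of $B$ between distinct $q_j$ are removed by successive approximation. This only requires division by the series $w\partial_w(q_i-q_j)$, which are units in $R((w^{1/d}))$ after a localization of $R$. The resulting decomposition is unique, so the other derivations preserve it.

On the block of $q_j$, the operator $w\nabla_w-w\partial_wq_j$ preserves a lattice, and hence so does its $p$-curvature. If $\phi_i$ occurs in that block, then $w\partial_w(\phi_i-q_j)$ has no pole modulo $p$. For large $p$ this forces $q_j$ to be the polar part of $\phi_i$.
\end{proof}

\subsection{A rationality criterion}

Let $F_0$ be a finite extension of $\QQ(z)=\QQ(z_1,\dots,z_l)$. A \emph{Gauss place} above $p$ is an extension to $F_0$ of the $p$-adic Gauss norm. If $F_0$ is the fraction field of a finitely generated ring, then for $p\gg0$ these places correspond to its minimal primes above $p$. The next statement combines the Borel--Dwork argument with size estimates in the manner of Malgrange \cite{Ma} and Sibuya--Sperber \cite{SS}.

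\begin{prop}\label{prop:criterion}
Let $u=\sum u_k\eps^k\in F_0[[\eps]]$, and suppose the following.

a) For some extension $F$ of $F_0$, the series $u$ lies in a differential subfield $K\supset F(\eps)$ of $F((\eps))$ such that $\Der_{F(\eps)}(K,F((\eps)))$ is quasi-unipotent.

b) For $p\gg0$ and every Gauss place above $p$, the $u_k$ are integral, and $u$ is a quotient of two series which converge for $|\eps|\leq\rho_p=p^{1/(3p)}$.

Then $u$ is a rational function.
\end{prop}

\begin{proof}
We may enlarge $F_0$ by finitely many elements. Let $R_0\subset F_0$ be a subring, finite free over $\ZZ[z]$, with fraction field $F_0$. For each place $v$ of $\QQ$, we norm $R_0\otimes\QQ$ by means of a monomial basis. We take the maximum of the coefficients for finite $v$, and a large multiple of the sum of their absolute values for $v=\infty$. These norms are submultiplicative.

\emph{Step 1.} We claim that there is $0\neq D\in\ZZ[z]$ such that
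\begin{equation}\label{eq:size}
D^{k+1}u_k\in R_0\otimes\QQ,\qquad\|D^{k+1}u_k\|_v\leq C_v^{k+1}\quad\text{for all }k\text{ and }v.
\end{equation}
For this we may replace $\eps$ by a root, and so assume that the exponents in a) are integers.

Let $H(\eps,u,\dots,u^{(d)})=0$ be an equation of minimal order and degree. Differentiating it shows that $\mathbf u=(u,\dots,u^{(d)})$ satisfies a rational system $\mathbf u'=\Phi(\eps,\mathbf u)$, with $H$ as a first integral. The linearization of this system along $\mathbf u$ is an extension of a trivial module by a quotient of the module in a). So a matrix $G$, with entries in $F(\eps)$, transforms it into $\eps y'=(A+O(\eps))y$, where $A$ is a nilpotent integer matrix.

Substitute $\mathbf u=\mathbf u^\flat+\eps^NGy$, where $N$ is large and $\mathbf u^\flat$ is a still longer truncation of $\mathbf u$. The Taylor coefficients of $\Phi$ of degree $i$ at $\mathbf u^\flat$ have poles of order $O(i)$, uniformly in the truncation. So the system becomes
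\[
\eps y'=(A-N)y+\eps P(\eps,y),\qquad y(0)=0,
\]
with $P$ rational and regular at the origin. Thus
$y_k=(k+N-A)^{-1}[\eps^{k-1}]P(\eps,y)$.

Unwinding this recursion writes $y_k$ as a sum over at most $C^k$ labelled rooted trees. The root has label $k$, and each label exceeds the sum of the labels of its children. A tree contributes a factor $(j+N-A)^{-1}$ for each label $j$, and a product of at most $k$ coefficients of $P$, of total degree at most $2k$. The coefficients of $P$ satisfy bounds of the form \eqref{eq:size}. So it only remains to show that $\sum v_p(j+N)=O(k)$ for each fixed $p$, the sum being over the vertices of a tree.

Fix a power $q\geq2N$ of $p$, and mark the vertices with $q\mid j+N$. A marked vertex has label at least $q/2$, so at most $2k/q$ marked vertices have no marked descendant. Fewer than this have two or more maximal marked descendants. At most $k/q$ have exactly one, because nested marked labels differ by at least $q$. Hence at most $5k/q$ vertices are marked. For the finitely many smaller $q$ we use the bound $k$. Summing over $q$ proves \eqref{eq:size}.

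\emph{Step 2.} By b), we may take $C_p=1$ for almost all $p$. After multiplying $D$ by an integer, and replacing $u(\eps)$ by $Du(D\eps)$, we may assume that $u_k\in R_0$ and $\|u_k\|_\infty\leq C^{k+1}$, with $C>1$. Condition b) still holds. Since $\sum p^{-1}\log p=\infty$, there is a finite set $\Sigma$ of large primes with $\prod_{p\in\Sigma}\rho_p>C^2$.

Consider a Gauss place above $p\in\Sigma$. By Weierstrass preparation, the product of $u$ with some polynomial with constant term $1$ converges for $|\eps|\leq\rho_p$. Let $d_0\geq1$ bound the degrees of these finitely many polynomials. Put
\[
H_k=\det(u_{k+i+j})_{0\leq i,j<2d_0}\in R_0 .
\]
Column operations replace the last $d_0$ columns by coefficients of the product. Since $R_0/p$ is reduced for large $p$, this gives $\|H_k\|_p=O(\rho_p^{-d_0k})$. We also have $\|H_k\|_\infty=O(C^{2d_0k})$.

A nonzero element $H$ of $R_0$ satisfies $\|H\|_\infty\prod_{p\in\Sigma}\|H\|_p\geq1$. Hence $H_k=0$ for all large $k$, and $u$ is rational by the Hankel determinant criterion.
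\end{proof}

\end{document}
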